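\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\mdeg}{mdeg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tame}{Tame}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}
\title{On wild multidegrees of automorphisms of $\C^{n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{polynomial automorphism, tame automorphism, wild automorphism, multidegree, locally nilpotent derivation}
\subjclass[2020]{14R10, 13N15, 13A35}

\begin{abstract}
We prove that the set $\mdeg(\Aut(\C^n))\setminus\mdeg(\Tame(\C^n))$ is infinite for every $n\geq3$, and we find its order of growth: the number of its elements with entries at most $N$ lies between two positive constant multiples of $N^{n-1}(\log N)^{n-2}$. Thus in every dimension $n\geq 3$ there are automorphisms whose wildness is forced by the degrees of their components alone. Kara\'s and Zygad\l o found such automorphisms for $n=3$ by means of the Shestakov--Umirbaev theory, which is not available in higher dimensions. We use instead leading forms of commuting derivations and $p$-th roots in large characteristic.
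\end{abstract}

\maketitle

\section{Introduction}

A polynomial automorphism of $\C^n$ is \emph{tame} if it belongs to the subgroup $\Tame(\C^n)\subset\Aut(\C^n)$ generated by the affine automorphisms and the triangular ones,
\[
(X_1,\ X_2+f_2(X_1),\ \ldots,\ X_n+f_n(X_1,\ldots,X_{n-1})),
\]
and it is \emph{wild} otherwise. The \emph{multidegree} of $F=(F_1,\ldots,F_n)$ is $\mdeg F=(\deg F_1,\ldots,\deg F_n)$. A \emph{wild multidegree} is an element of $\mdeg(\Aut(\C^n))\setminus\mdeg(\Tame(\C^n))$.

All automorphisms of $\C^2$ are tame \cite{Jung}. Shestakov and Umirbaev \cite{SU} developed a reduction theory for $\Tame(\C^3)$ and deduced that Nagata's automorphism is wild. This theory is the basis of the work on multidegrees in dimension three. Kara\'s \cite{K1} used it to show that $(3,4,5)\notin\mdeg(\Tame(\C^3))$, and many further triples were excluded in \cite{K2,Ku1}. Kara\'s and Zygad\l o \cite{KZ1} found the first wild multidegrees, namely $(4k-3,4k-1,4k+1)$ for $k\geq2$, and gave more families in \cite{KZ2}.

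These examples do not pass to higher dimensions. Nagata's automorphism becomes tame after one variable is added \cite{Smith}, and it follows that $(4k-3,4k-1,4k+1,e)\in\mdeg(\Tame(\C^4))$ for every $e\geq1$. For $n\geq4$ even the existence of a wild automorphism is listed as open in \cite{Ku2}. Our main result is the following.

\begin{theorem}\label{main}
For every $n\geq3$ there are infinitely many wild multidegrees. More precisely, there are constants $c_n,C_n>0$ such that the number $W_n(N)$ of wild multidegrees in $\{1,\ldots,N\}^n$ satisfies
\[
c_nN^{n-1}(\log N)^{n-2}\leq W_n(N)\leq C_nN^{n-1}(\log N)^{n-2}
\]
for all large $N$.
\end{theorem}

The wild multidegrees that we construct do not come from lower dimensions. Let $\Gamma_n\supset\Tame(\C^n)$ be the group generated by the affine automorphisms and all the maps
\begin{equation}\label{gen}
(\varphi(X_1,\ldots,X_{n-1}),\ X_n+f(X_1,\ldots,X_{n-1})),\qquad\varphi\in\Aut(\C^{n-1}).
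\end{equation}
We prove the lower bound for the set $\mdeg(\Aut(\C^n))\setminus\mdeg(\Gamma_n)$. An explicit family is given in Example \ref{example}.

Theorem \ref{main} implies that $\Aut(\C^n)\neq\Tame(\C^n)$, but it requires much more than one wild automorphism. We have to prove that \emph{every} automorphism with the given degrees is wild, with no information about its coefficients or its inverse. Section \ref{s2} gives a criterion of wildness in terms of the inverse. Section \ref{s3} gives a degree inequality in characteristic $p$, which also leads to the upper bound. In Section \ref{s4}, the main part of the paper, we use this inequality to show that certain multidegrees force the criterion to apply. In Section \ref{s5} we realize and count these multidegrees.

Throughout, $\N=\{0,1,2,\ldots\}$, $n\geq3$, $m=n-2$ and $B=\C[X_1,\ldots,X_n]$. The symbol $\deg$ without a subscript always means the total degree in $X_1,\ldots,X_n$. The components of an automorphism $F$ form a second system of variables of $B$. If real weights $w$ are assigned to a system of variables, then $w(f)$ is the largest weight of a monomial of $f$, and the \emph{leading form} $f^w$ is the part of $f$ of that weight. We write $\doteq$ for equality up to a nonzero constant factor, and we allow such a factor in a monomial.

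\section{Leading forms of the inverse of a tame automorphism}\label{s2}

Write the components of an automorphism as $F=(x_1,\ldots,x_m,y,z)$. Fix $a=(a_1,\ldots,a_m)\in\N^m$ with all $a_i\geq2$, and put
\[
R=x^az-y^2,\qquad x^a=x_1^{a_1}\cdots x_m^{a_m}.
\]
For $u\in\mathbb R^m$ and $h\in\mathbb R$ we define weights $w_h$ by
\[
w_h(x_i)=u_i,\qquad w_h(y)=h,\qquad w_h(z)=2h-a\cdot u .
\]
The \emph{level} of a monomial $x^\alpha y^jz^l$ is $j+2l$. The polynomial $R$ is homogeneous of level $2$ and of $w_h$-weight $2h$.

\begin{theorem}\label{criterion}
Let $u_1,\ldots,u_m$ be linearly independent over $\Q$, and let $P$ be one of $X_1,\ldots,X_n$, written as a polynomial in $x,y,z$. If $F\in\Gamma_n$, then $R\nmid P^{w_h}$ for all large $h$.
\end{theorem}

We use leading forms of locally nilpotent derivations, a method due to Makar-Limanov. It was applied to coordinates and automorphisms in \cite{HML} and \cite{BV}. We recall two classical facts; see \cite{Fr}, and \cite{Re} for the second one.

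\begin{proposition}\label{lnd}
{\rm(a)} A locally nilpotent derivation of a domain of characteristic zero that kills a nonzero product kills both factors.

{\rm(b)} If $K$ is a field of characteristic zero, then the kernel of a nonzero locally nilpotent $K$-derivation of a polynomial ring in two variables over $K$ is $K[v]$ for some coordinate $v$.
\end{proposition}

Let $K=\C(x_1,\ldots,x_m)$. Since $z=x^{-a}(y^2+R)$, we have
\[
B\subset L:=\C[x_1^{\pm1},\ldots,x_m^{\pm1},y,R]\subset K[y,R].
\]
The ring $L$ is $\Z^n$-graded by the exponents of $x,y,R$. A nonzero derivation $\partial$ of $B$ extends to $L$, where it is a finite sum of $\Z^n$-homogeneous derivations. Given weights $\nu$ of $x,y,R$, let $\partial^\nu$ be the sum of those of largest weight. For $f\neq0$ the element $\partial^\nu f^\nu$ is either $0$ or $(\partial f)^\nu$. In particular, $\partial f=0$ implies $\partial^\nu f^\nu=0$. If two derivations commute, so do their leading forms.

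\begin{lemma}\label{G}
Assume that $\nu(R)<2\nu(y)$, and let $\partial\neq0$ be a locally nilpotent derivation of $B$. Then $\partial^\nu$ preserves the ring $G=\C[x,y,x^{-a}y^2,R]$, and it extends to a nonzero locally nilpotent $K$-derivation of $K[y,R]$. In particular, each $X_j^\nu$ is killed by such a derivation.
\end{lemma}

\begin{proof}
As $y^2=x^az-R$, the elements $x^\alpha y^iz^jR^l$ with $i\in\{0,1\}$ span $B$. Their leading forms $x^{\alpha-ja}y^{i+2j}R^l$ are distinct monomials, and they span $G$. Hence $G$ is the span of the leading forms of all nonzero elements of $B$. It follows that $\partial^\nu$ preserves $G$ and is locally nilpotent on it.

The ring $G$ is the coordinate ring of the hypersurface $x^aZ=y^2$ in the affine space with coordinates $x,y,Z,R$. Since all $a_i\geq2$, its singular locus is exactly its intersection with $\{x_1\cdots x_m=0\}$. The action of $(\C,+)$ defined by $\partial^\nu$ preserves the smooth locus. On an orbit in the smooth locus, $x_i$ is a polynomial in one variable without zeros, so it is constant. Thus $\partial^\nu x_i=0$, and $\partial^\nu$ is locally nilpotent on the localization $K[y,R]$ of $G$. For the last assertion take $\partial=\partial/\partial X_i$ with $i\neq j$.
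\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
By a \emph{frame} we mean the $\C$-span of the partial derivatives with respect to some system of variables of $B$. The elements of a frame are commuting locally nilpotent derivations. Two of them that are linearly independent over $\C$ are, as vector fields, independent at every point of $\C^n$.

An affine change of variables does not change the frame, and a change of the form \eqref{gen} does not change the last partial derivative. Since $F\in\Gamma_n$, there are therefore nonzero derivations $\partial_0,\ldots,\partial_r$ such that $\partial_0P=0$, $\partial_r=\partial/\partial z$, and any two consecutive ones lie in a common frame.

Take a small $\varepsilon>0$ such that $u_1,\ldots,u_m,\varepsilon$ are linearly independent over $\Q$, and put $\nu(x_i)=u_i$, $\nu(y)=h$, $\nu(R)=2h-\varepsilon$. For large $h$, the finitely many exponents $(\alpha,j,l)$ occurring in $P,\partial_0,\ldots,\partial_r$ are ordered by $\nu$ first according to the level $j+2l$ and then according to $\alpha\cdot u-\varepsilon l$. There are no ties, so each $\partial_i^\nu$ is $\Z^n$-homogeneous. By Lemma \ref{G} and Proposition \ref{lnd}, it kills a nonconstant monomial in $y,R$, and hence kills $y$ or $R$. Being locally nilpotent, it has, up to a constant factor, one of the forms
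\[
\text{(I)}\quad x^\alpha R^j\partial_y,\qquad\qquad\text{(II)}\quad x^\alpha y^j\partial_R,
\]
where $\partial_y,\partial_R$ are the partial derivatives of $K[y,R]$.

We claim that consecutive derivations have the same type. Suppose instead that $\partial,\partial'$ are consecutive, in either order, with $\partial^\nu\doteq x^\alpha R^j\partial_y$ and $\partial'^\nu\doteq x^{\alpha'}y^{j'}\partial_R$. These leading forms commute, and
\[
[R^j\partial_y,\ y^{j'}\partial_R]=j'R^jy^{j'-1}\partial_R-jy^{j'}R^{j-1}\partial_y .
\]
So $j=j'=0$. Thus $\partial$ lowers the level by at least $1$, and $\partial'$ lowers it by at least $2$. Consequently
\[
\partial x_i=\partial'x_i=0,\qquad\partial'y=0,\qquad\partial y\in\C[x],\qquad(\partial y)^\nu\doteq x^\alpha .
\]
Moreover $\partial^\nu(x^{-a}y^2)\doteq x^{\alpha-a}y$ belongs to $G$, so $\alpha_i\geq a_i$ for all $i$. Hence $\partial y$ is nonconstant. At a zero of $\partial y$ both vector fields $\partial,\partial'$ are multiples of $\partial/\partial z$. This is impossible for independent elements of a frame, and the claim follows.

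The derivation $\partial_r=x^a\partial_R$ has type (II), hence so does $\partial_0$. As $\partial_0^\nu P^\nu=0$, the monomial $P^\nu$ does not involve $R$. For $\varepsilon$ small enough and all large $h$, this monomial is a term of $P^{w_h}\in L$. Therefore $R\nmid P^{w_h}$.
\end{proof}

\section{Linear relations between the degrees of an automorphism}\label{s3}

For a sequence $d=(d_1,\ldots,d_n)$ of positive integers, put $|d|=d_1+\cdots+d_n$. Let $\rho(d)$ be the least integer that can be written as $\mu\cdot d=\mu'\cdot d$ with distinct $\mu,\mu'\in\N^n$. By minimality, such $\mu,\mu'$ have disjoint supports, and the entries of $\mu-\mu'$ have no common divisor.

\begin{theorem}\label{window}
{\rm(a)} If $\rho(d)\leq\max_id_i$, then $d\in\mdeg(\Tame(\C^n))$.

{\rm(b)} If $d\in\mdeg(\Aut(\C^n))$, then $\rho(d)\leq|d|$.
\end{theorem}

Part (a) uses the constructions of Kara\'s \cite{K1} and Zygad\l o \cite{Zy}. When the ideal of relations between the highest homogeneous parts of the components is principal, (b) follows from a theorem of Bonnet and V\'en\'ereau \cite{BV}.

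For the general case we pass to characteristic $p$. The decomposition in the next lemma is familiar from the theory of test ideals \cite{BMS}, and the proof expresses the independence of the Cartier operator from coordinates.

\begin{lemma}\label{frob}
Let $\Bbbk$ be an algebraically closed field of characteristic $p$, and let $F$ be an automorphism of $\Bbbk^n$ with multidegree $d$. Write $f\in B_\Bbbk=\Bbbk[X_1,\ldots,X_n]$ in the unique form
\[
f=\sum_{\alpha\in\{0,\ldots,p-1\}^n}f_\alpha^{\,p}F^\alpha,\qquad f_\alpha\in B_\Bbbk .
\]
Then $p\deg f_\alpha\leq\deg f+(p-1)(|d|-n)-\alpha\cdot d$.
\end{lemma}

\begin{proof}
Let $\pi=(p-1,\ldots,p-1)$ and $\tau_F(f)=f_\pi^{\,p}$. Then $f_\alpha^{\,p}=\tau_F(F^{\pi-\alpha}f)$. This shows that $\tau_F$ freely generates $\Hom_{B_\Bbbk^p}(B_\Bbbk,B_\Bbbk^p)$ as a $B_\Bbbk$-module, where $B_\Bbbk^p$ is the subring of $p$-th powers. The same is true of the map $\tau_X$ defined by the variables $X_i$. So $\tau_F(f)=\tau_X(cf)$ for a unit $c$ of $B_\Bbbk$, that is, for a nonzero constant. It remains to observe that $\deg\tau_X(f)\leq\deg f-n(p-1)$.
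\end{proof}

We always apply the lemma in the following way. Let $F\in\Aut(\C^n)$. The nonzero coefficients of $F$ and $F^{-1}$, together with their inverses, generate a subring of $\C$. We may adjoin finitely many other numbers to it. This ring has a homomorphism to $\Bbbk=\overline{\mathbb F}_p$ for every large prime $p$. We obtain an automorphism of $\Bbbk^n$, still denoted by $F$, and the monomials occurring in $F$ and $F^{-1}$ are unchanged. We call this \emph{reducing modulo $p$}.

Let $P$ be one of the $X_j$, let $s$ be a positive integer, and put
\[
t=s/p,\qquad P^s=\sum_\alpha Q_\alpha^pF^\alpha .
\]
Lemma \ref{frob} gives
\begin{equation}\label{degQ}
\deg Q_\alpha\leq t+|d|-n-\alpha\cdot d/p .
\end{equation}
Now give $F_1,\ldots,F_n$ weights $w=(w_1,\ldots,w_n)$. Different summands $Q_\alpha^pF^\alpha$ contain different monomials in $F_1,\ldots,F_n$. Therefore
\begin{equation}\label{wQ}
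w(Q_\alpha)\leq\omega_\alpha:=t\,w(P)-\alpha\cdot w/p,\qquad(P^w)^s=\sum_\alpha\overline Q_\alpha^{\,p}F^\alpha,
\end{equation}
where $\overline Q_\alpha$ is the part of $Q_\alpha$ of weight $\omega_\alpha$, which may be zero.

\begin{proof}[Proof of Theorem \ref{window}]
We may assume that $d_n=\max_id_i\geq2$.

(a) If $d_n=\sum_{i<n}\mu_id_i$ with $\mu_i\in\N$, take $F_i=X_i+X_n^{d_i}$ for $i<n$ and $F_n=X_n+\prod_{i<n}F_i^{\mu_i}$. Otherwise, let $\rho=\rho(d)=\mu\cdot d=\mu'\cdot d$ as above. Then $\mu_n=\mu'_n=0$. Choose $j$ in the union of the two supports with $d_j$ minimal; say $\mu_j>0$. The number $d_n-\rho\geq0$ is not a multiple of $d_j$, so $d_n=\rho+(r-1)d_j+e$ with $r\geq1$ and $1\leq e<d_j$. Put
\[
F_j=X_j+X_n^{d_j}+X_n^e,\qquad F_i=X_i+X_n^{d_i}\quad(i\neq j,n).
\]
Then $F^\mu-F^{\mu'}$ has degree at most $\rho-d_j+e$, and it contains $X_n^{\rho-d_j+e}$ with coefficient $\mu_j$. With $F_n=X_n+F_j^r(F^\mu-F^{\mu'})$ we get a tame automorphism of multidegree $d$.

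(b) Suppose that $\mdeg F=d$ and $\rho(d)\geq|d|+1$. Use the weights $w=d$, and choose $P=X_j$ involving $F_n$. Then $w(P)\geq d_n\geq|d|/n$. Reduce modulo a large prime, and choose $s$ such that $|d|+\frac12\leq t\,w(P)<|d|+1$. Some $\overline Q_\alpha$ is nonzero. Its weight is less than $\rho(d)$, so it is a monomial, and hence $\deg Q_\alpha=\omega_\alpha$. Now \eqref{degQ} gives
\[
|d|-n\geq t\,w(P)-t\geq\Bigl(|d|+\frac12\Bigr)\Bigl(1-\frac1{w(P)}\Bigr)\geq|d|-n+\frac14,
\]
a contradiction.
\end{proof}

\section{Automorphisms of $\C^n$ with multidegree of the form $(d_1,\ldots,d_{n-2},D,2D-A)$}\label{s4}

The lower bound in Theorem \ref{main} rests on the following purely numerical criterion.

\begin{theorem}\label{numerical}
Let $d_1,\ldots,d_m,D$ be positive integers and let $a_1,\ldots,a_m\geq2$ be integers. Put
\[
\sigma=\sum_{i=1}^md_i,\qquad A=\sum_{i=1}^ma_id_i,\qquad d=(d_1,\ldots,d_m,D,2D-A),
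\]
and $\gamma=(a_1,\ldots,a_m,-2,1)$. Assume that
\begin{enumerate}
\item[(i)] $100\sigma\leq A\leq D/100$;
\item[(ii)] if $\mu,\mu'\in\N^n$ and $\mu\cdot d=\mu'\cdot d\leq20D$, then $\mu-\mu'\in\Z\gamma$.
\end{enumerate}
Then $d\notin\mdeg(\Gamma_n)$. In particular, $d\notin\mdeg(\Tame(\C^n))$.
\end{theorem}

The plan is as follows. We show that $R$ divides $P^{w_h}$ for $h=D$. If $F\in\Gamma_n$, then by Theorem \ref{criterion} this divisibility is lost as $h$ grows. From the leading form at the moment when it is lost we extract a polynomial $\Delta$ of small degree whose level curves in the $(y,z)$-plane are hyperbolas. The vector field tangent to these hyperbolas then gives a contradiction.

Let $F=(x_1,\ldots,x_m,y,z)$ be an automorphism with multidegree $d$. Note that $|d|=3D-A+\sigma$. Condition (ii), applied to the exponents of $x_1^D$ and $y^{d_1}$, shows that $\sigma\geq d_1>20$.

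Choose $u\in\mathbb R^m$ such that $u_1,\ldots,u_m,1$ are linearly independent over $\Q$, and let $w=w_D$ in the notation of Section \ref{s2}. We take $u$ so close to $(d_1,\ldots,d_m)$ that
\[
|w(F_i)-d_i|\leq\frac{d_i}{100D}\qquad(1\leq i\leq n).
\]
The sum of these errors is less than $1$, and $A':=a\cdot u$ satisfies $|A'-A|<1$. Two monomials have the same $w$-weight exactly when their exponents differ by an element of $\Z\gamma$. In that case they also have the same level.

\begin{lemma}\label{small}
Let $f\neq0$ and $w(f)\leq19D$. Then $\deg f\leq w(f)+1$. If $f^w$ is a monomial, in particular if $f$ does not involve $z$, then $\deg f\geq w(f)-1$. Both statements also hold after reducing $F$ modulo $p$.
\end{lemma}

\begin{proof}
Each monomial in $x,y,z$ occurring in $f$ has degree at most $20D$, and its degree and weight differ by at most $1/5$. This gives the first claim. Among these monomials, a smaller degree implies a smaller weight, and by (ii) equal degrees imply equal weights. So if $f^w$ is a monomial, then it is the only monomial of $f$ of maximal degree, and $\deg f=\deg f^w$.
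\end{proof}

\begin{proof}[Proof of Theorem \ref{numerical}]
Suppose that $F\in\Gamma_n$. Choose $P\in\{X_1,\ldots,X_n\}$ involving $z$, so that $w(P)\geq w(z)>D$.

\medskip\noindent\emph{Step 1. The leading form at $h=D$.}
We can write $P^w$ as a monomial times a product of $k_0\geq0$ factors $x^az-\lambda y^2$ with $\lambda\neq0$. We claim that
\begin{equation}\label{para}
w(P)\leq k_0(3D-A+2\sigma).
\end{equation}
This is an analogue of the ``parachute'' inequality in \cite{BV}.

Suppose that \eqref{para} fails. Reduce modulo a large prime, and choose $s$ such that
\[
3D-A+2\sigma-1\leq t\,w(P)\leq3D-A+2\sigma .
\]
Then $t\leq3$ and $sk_0<p$. The exponents of $z$ in the monomials of $(P^w)^s$ are therefore distinct modulo $p$. So a nonzero $\overline Q_\alpha$ in \eqref{wQ} is a monomial. Lemma \ref{small} and \eqref{degQ} give
\[
t\,w(P)-\alpha\cdot w/p-1\leq\deg Q_\alpha\leq3+(3D-A+\sigma)-\alpha\cdot d/p .
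\]
It follows that $\sigma\leq6$, which is false. This proves \eqref{para}.

In particular $k_0\geq1$. We return to characteristic zero. After multiplying $y$ by a constant, we may assume that $R\mid P^w$.

\medskip\noindent\emph{Step 2. The moment when divisibility by $R$ is lost.}
The function $h\mapsto w_h(P)$ on $[D,\infty)$ is convex and piecewise linear. Inside each interval of linearity the form $P^{w_h}$ is constant and $w$-homogeneous, and its level is the slope. On the first interval this form is $P^w$. On the last one it is not divisible by $R$, by Theorem \ref{criterion}. So there is a break point $D+\theta$, with $\theta>0$, such that $R$ divides the form $\Phi_-$ on its left but not the form $\Phi_+$ on its right. Put
\[
w'=w_{D+\theta},\qquad\Phi=P^{w'} .
\]
The parts of $\Phi$ of lowest and highest level are $\Phi_-$ and $\Phi_+$. In particular $R\nmid\Phi$.

In the variables $x,y,R$, all monomials of $\Phi_-$ have the same exponent of $x$ and the same level. The one with the least power of $R$ is $P^\nu$, where $\nu$ is obtained from $w_h$, for $h$ just below $D+\theta$, by slightly lowering the weight of $R$. This monomial involves $R$. By Lemma \ref{G} and Proposition \ref{lnd}(a) it cannot also involve $y$. Hence
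\[
\Phi_-\doteq x^bR^k,\qquad b\in\N^m,
\]
and $k\geq k_0$ by convexity. Put $\kappa=b\cdot u/k$. Since $k(\kappa+2D)=w(\Phi_-)\leq w(P)$, we get from \eqref{para} that
\begin{equation}\label{kappa}
\kappa\leq D-A+2\sigma,\qquad w'(P)=k(\kappa+2D+2\theta).
\end{equation}

Next we show that $\Phi$ has a term of level at least $3k$. Regard $\Phi$ as an element of $K[y,R]$, and let $\beta$ be the minimum of $j/(k-l)$ over its monomials $y^jR^l$ with $l<k$. Such monomials exist because $R\nmid\Phi$, and $\beta>2$ because they have level greater than $2k$. Let $\Phi_1$ be the sum of the terms of $\Phi$ with $j+\beta l=\beta k$, which is the least value of $j+\beta l$. For small $\varepsilon>0$ we have $\Phi_1=P^\nu$, where
\[
\nu(x_i)=u_i,\qquad\nu(y)=D+\theta-\varepsilon,\qquad\nu(R)=2(D+\theta)-\beta\varepsilon .
\]
By Lemma \ref{G} and Proposition \ref{lnd}(b), $\Phi_1\in K[v]$ for a coordinate $v$ of $K[y,R]$ with $v(0,0)=0$. Then $v$ divides $\Phi_1$, so $v$ is homogeneous for the weights $(1,\beta)$. It has a nonzero linear part, and it involves both $y$ and $R$ because $\Phi_1$ does. Thus $\beta$ is an integer, $\beta\geq3$, and $\Phi_1\doteq x^b(R-\lambda y^\beta)^k$ with $\lambda\in K^*$. So $\Phi$ has a term of level $\beta k\geq3k$.

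A monomial in $x,y,z$ of level $j$ has $w'$-weight at least $jw'(z)/2$. Hence $\kappa+2D+2\theta\geq3(D+\theta)-3A'/2$. Together with \eqref{kappa} and (i), this gives
\begin{equation}\label{theta}
\theta\leq0.53A,\qquad w'(P)/k<3D+7\theta-1,\qquad3D+7\theta<3.1D<2w'(z).
\end{equation}
In particular, a polynomial of $w'$-weight at most $3.1D$ has only terms of level at most $3$.

For the rest of the proof we reduce modulo one large prime $p$, in such a way that $R\nmid\Phi$ remains true. The conditions imposed on $p$ below depend only on the data already fixed.

\medskip\noindent\emph{Step 3. The form $\Phi$ is nearly a power.}
We prove that $\Phi$ has an irreducible factor
\begin{equation}\label{S}
S=x^cR+g_1yz+g_2y^3,\qquad g_1,g_2\in\Bbbk[x],\quad g_1\neq0,
\end{equation}
whose multiplicity $\ell$ satisfies
\begin{equation}\label{ell}
w'(P)\leq\ell(3D+7\theta).
\end{equation}

Choose $s$ with $3D+7\theta-1\leq t\,w'(P)\leq3D+7\theta$, and apply \eqref{wQ} to the weights $w'$. We have $t<4$. By \eqref{theta}, $sk>p$, and each $Q_\alpha$ has degree at most one in $z$. Let $r_\alpha,\overline r_\alpha\in\Bbbk[x,y]$ be the coefficients of $z$ in $Q_\alpha,\overline Q_\alpha$. Since $\deg_z\Phi^s\geq sk>p$, there is an index $\alpha'$ with $\overline r_{\alpha'}\neq0$. From \eqref{degQ} and the inequality $\alpha\cdot(w'-d)/p\leq1+3\theta$ we get, for every $\alpha$,
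\begin{equation}\label{gap}
\deg Q_\alpha\leq\omega_\alpha-(4\theta+A-\sigma-6)\leq\omega_\alpha-4\theta-3 .
\end{equation}

Consider $H=r_\alpha Q_{\alpha'}-r_{\alpha'}Q_\alpha\in\Bbbk[x,y]$. Its $w'$-weight is at most
\[
\omega:=\omega_\alpha+\omega_{\alpha'}-w'(z)\leq4D+12\theta+A'<5D,
\]
so $\deg_yH\leq4$. Since $w\leq w'$, Lemma \ref{small} gives $\deg r_\alpha\leq\omega_\alpha-w'(z)+1$, and likewise for $\alpha'$. By \eqref{gap}, $\deg H\leq\omega-4\theta-2$. If $H\neq0$, then Lemma \ref{small} yields
\[
w'(H)\leq w(H)+4\theta\leq\deg H+1+4\theta<\omega .
\]
In every case the part of $H$ of weight $\omega$ vanishes, which means that $\overline r_\alpha\overline Q_{\alpha'}=\overline r_{\alpha'}\overline Q_\alpha$. Let $S$ be the irreducible factor of $\overline Q_{\alpha'}$ that involves $z$. It divides every $\overline Q_\alpha$, so $S^p\mid\Phi^s$ by \eqref{wQ}. Its multiplicity $\ell$ in $\Phi$ is thus at least $1/t$, and \eqref{ell} follows.

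It remains to find the shape of $S$. It is $w'$-homogeneous, and by \eqref{ell} its weight is at most $3D+7\theta$. So its terms have level at most $3$. Its part of lowest level divides $x^bR^k$, and hence equals $x^c$ or $x^cR$ after scaling $S$. In the first case $R^k$ divides the part of lowest level of $\Phi/S^\ell$, so that $w'(P)\geq(\ell+k)w'(z)$. But \eqref{theta} and \eqref{ell} give
\[
2w'(P)\leq(\ell+k)(3D+7\theta)<2(\ell+k)w'(z).
\]
So the second case holds, and $S=x^cR+g_1yz+g_2y^3$.

Suppose that $g_1=0$. Then $g_2\neq0$, because $R\nmid\Phi$, and homogeneity gives $c\cdot u\geq D+\theta$. As $x^{\ell c}$ divides $x^b$, we obtain from \eqref{ell} and \eqref{kappa} that
\[
\kappa\geq\frac\ell k(D+\theta)\geq\frac{(\kappa+2D+2\theta)(D+\theta)}{3D+7\theta}.
\]
Hence $\kappa\geq(D+\theta)^2/(D+3\theta)\geq D-\theta\geq D-0.53A$. This contradicts \eqref{kappa}, and \eqref{S} is proved.

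\medskip\noindent\emph{Step 4. A polynomial of small degree.}
Write $\Phi=S^\ell\Psi$. Since $w'(S)\geq w'(yz)=3D+3\theta-A'$, inequality \eqref{ell} gives
\[
w'(\Psi)\leq\ell(4\theta+A')\leq4A\ell\leq0.04D\ell .
\]
So the degrees of $\Psi$ in $y$ and in $z$ are at most $0.04\ell$. In the lexicographic order with $z>y>x_1>\cdots>x_m$, the leading monomial of $S$ comes from $g_1yz$. Hence the exponents of $y$ and $z$ in the leading monomial of $\Phi$ both lie in $[\ell,1.04\ell]$.

Now choose a new $s$ such that $1.9\leq t\ell\leq1.91$. This is possible when $p\geq100\deg_zP$, because $\ell\leq\deg_zP$. The exponents of $y$ and $z$ in the leading monomial of $\Phi^s$ lie in $[1.9p,2p)$. So this monomial has the form $(x^{b'}yz)^pF^\alpha$, where $\alpha\in\{0,\ldots,p-1\}^n$ and $\alpha_{n-1},\alpha_n\geq0.9p$. Put $\Delta=Q_\alpha$ for this $s$ and this $\alpha$.

By \eqref{wQ}, the form $\overline Q_\alpha$ contains $x^{b'}yz$, and so it equals $\Delta^{w'}$. Since $S^p\mid\Phi^s$, the uniqueness of the decomposition in Lemma \ref{frob} shows that $S\mid\Delta^{w'}$. Furthermore, \eqref{degQ} and \eqref{wQ} give
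\begin{align*}
\deg\Delta&\leq2+\sigma+0.1(3D-A)\leq0.3D,\\
w'(\Delta)&\leq1.91(3D+7\theta)-0.9(3D+3\theta-A')\leq3.1D .
\end{align*}
Thus $\Delta$ has only terms of level at most $3$, and
\[
\Delta=Uz+q,\qquad U=r_0+r_1y,
\]
where $r_0,r_1\in\Bbbk[x]$, $r_1\neq0$, $q\in\Bbbk[x,y]$ and $\deg_yq\leq3$.

Divide $q$ by $U$ over $\Bbbk(x)$, writing $q=Uq_1+q_0$ with $q_0\in\Bbbk(x)$. With $V=z+q_1$ we have
\[
\Delta=UV+q_0,\qquad\Bbbk(x)[y,z]=\Bbbk(x)[U,V].
\]
Both $r_1^3V$ and $r_1^3q_0$ are polynomials. Let $U_0,V_0\in B_\Bbbk$ be the primitive parts over $\Bbbk[x]$ of $U$ and $r_1^3V$. We claim that
\begin{equation}\label{UV}
\deg U_0\geq D-1,\qquad\deg V_0\geq D-1 .
\end{equation}
For $U_0$ this follows at once from Lemma \ref{small}. For $V_0$ we use the identity
\begin{equation}\label{id}
gUV_0=r_1^3\Delta-r_1^3q_0,\qquad g\in\Bbbk[x].
\end{equation}
We have $w(r_0),w(r_1)\leq2D$, and $q_0$ is the value of $q$ at $y=-r_0/r_1$. Hence $w(V_0)\leq10D$. As $V_0$ involves $z$, it suffices by Lemma \ref{small} to show that $V_0^w$ is a monomial.

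Suppose that it is not. The terms of $V_0$ have level at most $2$, and two distinct monomials of equal $w$-weight have the same level, which is at least $2$. So $V_0^w$ has level $2$, and since $\theta>0$ we get $V_0^{w'}=V_0^w$. Then the $w'$-leading form of $gUV_0$ has no term of level $0$. The same is true for $r_1^3\Delta$, whose leading form is divisible by $S$. By \eqref{id}, these two polynomials differ only in level $0$, so their leading forms are equal. As $S$ is irreducible and involves $z$, it must divide $V_0^{w'}$. This is impossible, because $S$ has a term of level $3$. So \eqref{UV} holds.

\medskip\noindent\emph{Step 5. The contradiction.}
In the variables $x,y,z$, consider the derivation
\[
E=\frac{\partial\Delta}{\partial z}\frac{\partial}{\partial y}-\frac{\partial\Delta}{\partial y}\frac{\partial}{\partial z}
\]
of $B_\Bbbk$. Up to a nonzero constant, $Ef$ is the Jacobian determinant of $(x_1,\ldots,x_m,\Delta,f)$ with respect to $X_1,\ldots,X_n$. Therefore
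\begin{equation}\label{degE}
\deg Ef\leq\deg f+\sigma+\deg\Delta\leq\deg f+0.31D .
\end{equation}
We have $EU=r_1U$, and so $\deg r_1\leq0.31D$. From $E\Delta=0$ we get $EV=-r_1V$.

Grade $\Bbbk(x)[U,V]$ by giving $U$ and $V$ the weights $1$ and $-1$. On the component of weight $i$, the derivation $E$ is multiplication by $ir_1$. The $X_j$ generate $B_\Bbbk$, which contains $U$. So some $X_j$ has a nonzero component $\xi$ of weight $i_0\neq0$. For this $X_j$ choose $I=|i_0|$ maximal. Since $y$ and $z$ have degrees at most $1$ and $2$ in $U,V$, the number $I$ is at most the largest level occurring in $X_1,\ldots,X_n$. That level does not depend on $p$, so we may assume that $p>2I$. Then
\[
f:=\Bigl(\prod_{|i|\leq I,\ i\neq i_0}(E-ir_1)\Bigr)X_j\doteq r_1^{2I}\xi
\]
is a nonzero element of $B_\Bbbk$. It is divisible by $U^I$ or by $V^I$ in $\Bbbk(x)[y,z]$. By Gauss's lemma it is divisible by $U_0^I$ or by $V_0^I$ in $B_\Bbbk$. Now \eqref{UV} and \eqref{degE} give
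\[
I(D-1)\leq\deg f\leq1+0.62\,ID .
\]
This is false, and the theorem is proved.
\end{proof}

\section{Proof of the main theorem}\label{s5}

We first realize the sequences of Theorem \ref{numerical} by a variant of Nagata's construction.

\begin{lemma}\label{realize}
Let $d_1,\ldots,d_m,a_1,\ldots,a_m$ be positive integers, let $A=\sum a_id_i$, and let $D>2A$ be an integer. Then $(d_1,\ldots,d_m,D,2D-A)\in\mdeg(\Aut(\C^n))$.
\end{lemma}

\begin{proof}
Start from the system of variables
\[
x_i=X_i+X_{n-1}^{d_i}\quad(i\leq m),\qquad y_0=X_{n-1},\qquad z_0=X_n+X_{n-1}^{D-2A},
\]
and put
\[
R=x^az_0-y_0^2,\qquad y=y_0+x^aR,\qquad z=z_0+2y_0R+x^aR^2 .
\]
Then $x^az-y^2=R$. So $R$, $y_0$ and $z_0$ belong to $\C[x,y,z]$, and $(x,y,z)$ is an automorphism. Finally, $\deg R=D-A$, whence $\deg y=D$ and $\deg z=2D-A$.
\end{proof}

Consequently, every sequence $d$ satisfying (i) and (ii) belongs to $\mdeg(\Aut(\C^n))\setminus\mdeg(\Gamma_n)$.

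Suppose that (i) holds and (ii) fails for $\mu,\mu'$. Subtract from $\mu-\mu'$ the multiple of $\gamma$ that makes the last entry zero. Since $|\mu_n-\mu'_n|\leq20$, we obtain integers $\lambda_1,\ldots,\lambda_{m+1}$, not all zero, such that
\begin{equation}\label{bad}
\sum_{i=1}^m\lambda_id_i+\lambda_{m+1}D=0,\qquad|\lambda_i|\leq\frac{60D}{d_i}\ \ (i\leq m),\qquad|\lambda_{m+1}|\leq60 .
\end{equation}

\begin{example}\label{example}
For an integer $q$, put $d_i=q^{m+1}+q^i$ and $a_i=100$ for $i\leq m$, and $D=20000\,mq^{m+1}+1$. Then (i) holds. In \eqref{bad} the $\lambda_i$ are bounded in terms of $n$. If $q$ exceeds this bound, then reading the relation modulo $q,q^2,\ldots,q^{m+1}$ shows that all $\lambda_i$ vanish. So
\[
\bigl(d_1,\ \ldots,\ d_m,\ D,\ 2D-100(d_1+\cdots+d_m)\bigr)
\]
is a wild multidegree for every large $q$.
\end{example}

\begin{proof}[Proof of Theorem \ref{main}]
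All implied constants depend only on $n$, and $N$ is large.

\medskip\noindent\emph{The lower bound.}
Consider all choices of integers with
\[
N^{1-\frac1n}\leq d_i\leq N^{1-\frac1{2n}},\qquad\frac{N}{800m}\leq a_id_i\leq\frac{N}{400m}\quad(i\leq m),\qquad\frac N4\leq D\leq\frac N2 .
\]
They satisfy $a_i\geq2$ and (i), and the entries of $d$ are at most $N$. For fixed $d_1,\ldots,d_m$ there are $\asymp N^{m+1}/(d_1\cdots d_m)$ choices of $(a,D)$. So there are $\asymp N^{m+1}(\log N)^m$ choices in all.

The vectors $\lambda$ that can occur in \eqref{bad} lie in a fixed set of size $O(N^{m/n})$. If $\lambda_{m+1}\neq0$, then $\lambda$ and $d_1,\ldots,d_m$ determine $D$. Such relations therefore exclude a proportion $O(N^{m/n-1})$ of the choices. If $\lambda_{m+1}=0$, then $\lambda$ determines one of $d_1,\ldots,d_m$ in terms of the others. The number of choices excluded by such relations is
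\[
\ll N^{m/n}\cdot\frac{N^{m+1}(\log N)^{m-1}}{N^{1-1/n}}=N^{m+1-\frac1n}(\log N)^{m-1}.
\]
Hence $\gg N^{m+1}(\log N)^m$ choices satisfy (ii). They give distinct sequences $d$, because by (ii) the number $A$ has only one representation $\sum_{i\leq m}a_id_i$ with $a\in\N^m$. Theorem \ref{numerical} and Lemma \ref{realize} now give the lower bound.

\medskip\noindent\emph{The upper bound.}
By Theorem \ref{window}, it suffices to count the sequences $d_1\leq\cdots\leq d_n\leq N$ with
\[
d_n<\rho(d)\leq|d| .
\]
There are only $O(N^{n-1}\log N)$ sequences with $d_1d_2\leq N$, so we assume that $d_1d_2>N$. Fix powers of two $M_1\leq\cdots\leq M_n\leq N$. We show that the box $M_i\leq d_i<2M_i$ contains $O(M_{n-1}M_n^{n-2})$ of the sequences in question.

Write $\rho(d)=\mu\cdot d=\mu'\cdot d$ with $\mu\neq\mu'$, and put $\lambda=\mu-\mu'$. Then $|\lambda_i|\ll M_n/M_i$. So the number of possible vectors $\lambda$ is $O(\Lambda)$, where $\Lambda=\prod_{i<n}(M_n/M_i)$.

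Suppose first that $\lambda_n\neq0$, say $\mu_n\geq1$. If $\mu_n\geq2$, then $2d_n\leq|d|$, and so $M_n\ll M_{n-1}$. If $\mu_n=1$, then $d_n<\rho(d)\leq|d|$ gives an index $j<n$ with $0<\lambda_jd_j\leq nd_{n-1}$. In both cases only $O(\Lambda M_{n-1}/M_n)$ vectors $\lambda$ are possible. Each of them determines $d_n$ from $d_1,\ldots,d_{n-1}$. This gives $O(M_{n-1}M_n^{n-2})$ sequences.

Suppose now that $\lambda_n=0$. Since $\rho(d)>d_n$, some $j<n$ has $|\lambda_j|\asymp M_n/M_j$. For $i\neq j,n$ we have $M_iM_j\gg d_1d_2>N$, and hence $M_i\gg|\lambda_j|$. The entries of $\lambda$ have no common divisor. So, for fixed $\lambda$, the number of solutions of
\[
\sum_{i\neq j,n}\lambda_id_i\equiv0\pmod{\lambda_j},\qquad M_i\leq d_i<2M_i,
\]
is $\ll|\lambda_j|^{-1}\prod_{i\neq j,n}M_i\ll M_n^{-1}\prod_{i<n}M_i$. Each solution determines $d_j$ and $\rho(d)$. The inequalities $\rho(d)-nd_{n-1}\leq d_n<\rho(d)$ then leave $O(M_{n-1})$ values of $d_n$. Summing over $\lambda$, we again get $O(M_{n-1}M_n^{n-2})$ sequences.

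Finally, the sum of $M_{n-1}M_n^{n-2}$ over the powers of two $M_{n-1}\leq M_n\leq N$ is $O(N^{n-1})$, and each of $M_1,\ldots,M_{n-2}$ takes $O(\log N)$ values. This completes the proof.
\end{proof}

\end{document}
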